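\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem*{GFF}{Free field theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\def\s{\sigma}\def\g{\gamma}\def\l{\lambda}\def\o{\omega}\def\O{\Omega}
\def\e{\varepsilon}\def\d{\delta}\def\Hh{\hat H}\def\R{\mathsf R}
\def\an{\mathbf a}\def\p{\mathfrak p}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\Large\bf Scaling limit of the multi-spin correlation functions\\[4pt]
of the critical XXZ spin-$\frac12$ chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The bosonization conjecture for the transverse spin is proven for the infinite XXZ chain in zero field with $0<\Delta\le1$, the Heisenberg point included. After normalization by the two-point function, every ground-state correlation function of the operators $\s^\pm$ converges to a correlation function of free-boson vertex operators. The convergence holds at equal times, in imaginary time and, in the sense of distributions, in real time. The proof combines an exact formula for a matrix element between Bethe states, a Lee--Yang correlation inequality, and the recent Gaussian free field limit of the six-vertex height function.

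\medskip\noindent{\it PACS:} 75.10.Pq, 02.30.Ik, 71.10.Pm
\end{abstract}

\section{Introduction}

The subject of this paper is the large-scale behaviour of the ground-state correlation functions of the XXZ chain
\begin{equation}\label{H}
H=\sum_{j=1}^{L}\left\{-\s_j^x\s_{j+1}^x-\s_j^y\s_{j+1}^y+\Delta\,\s_j^z\s_{j+1}^z\right\},\qquad
\Delta=\cos\g,\quad 0\le\g<\tfrac\pi2,
\end{equation}
on a ring of even length $L\to\infty$. Conjugation by $\prod_{j\,\rm odd}\s^z_j$ gives the antiferromagnetic chain with crossing parameter $\eta=i\g$, and multiplies $\s_j^\pm=\frac12(\s^x_j\pm i\s^y_j)$ by $(-1)^j$.

Zhang, Li, Cao, Yang, Shi and Wang \cite{Zhang} constructed the Bethe states of this chain with arbitrary boundary fields. A main purpose of such constructions is the computation of correlation functions. The basic prediction about these functions \cite{LP} is that $\s^\pm$ becomes, at large scales, the exponential of a free boson. The field theory of the $U(1)$-breaking boundary fields rests on the same prediction \cite{Aff}. We prove it in the bulk.

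Put $\nu=1-\g/\pi$ and $v=2\pi\sin\g/\g$. All formulas at $\g=0$ are understood as limits, except that
\[
\Psi(r)=r^{-\nu}\quad(\g>0),\qquad \Psi(r)=r^{-1}\sqrt{\log(2+r)}\quad(\g=0).
\]
Constants $c,C>0$ depend only on $\g$, and $A\asymp B$ means $cB\le A\le CB$. Let $\av{\cdot}_\infty$ be the limit of the ground states as $L\to\infty$. This limit exists \cite{Ryan}, although our proof applies to any limit point. Write $\s_j^\pm(t)=e^{iHt}\s_j^\pm e^{-iHt}$ and $G(r)=\av{\s^-_r\s^+_0}_\infty$.

\begin{Theorem}
Let $0<\Delta\le1$, and let $\e_1,\dots,\e_{2n}\in\{\pm1\}$ have sum zero. Then
\begin{equation}\label{main}
\lim_{N\to\infty}\frac{\big\langle\prod_{j=1}^{2n}\s^{\e_j}_{\lfloor Nx_j\rfloor}(Nt_j/v)\big\rangle_\infty}{G(N)^n}
=\prod_{j<k}\left[(x_j-x_k)^2-(t_j-t_k-i0)^2\right]^{\nu\e_j\e_k/2}
\end{equation}
in each of the following senses:
\begin{itemize}
\item[(a)] pointwise, for $t_j=-i\tau_j$ with $\tau_1>\dots>\tau_{2n}$;
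\item[(b)] as tempered distributions in real $x_j,t_j$;
\item[(c)] pointwise, for $t_j=0$ and distinct $x_j$.
\end{itemize}
The normalization satisfies $G(N)\asymp\Psi(N)$.
\end{Theorem}

The Euclidean limit is therefore conformally covariant, with scaling dimension $\nu/2$. One consequence is that a weak local $U(1)$-breaking field is described by the boundary sine-Gordon model.

\begin{Corollary}
Let $0<\Delta<1$ and $\l\in\mathbb C$, let $E_0$ be the ground-state energy, and take $\e_j=(-1)^j$. Then
\[
\lim_{N\to\infty}\Big\langle\exp\Big(-\tfrac Nv(H-E_0)+\tfrac{\l}{\sqrt{G(N)}}\,\s^x_0\Big)\Big\rangle_\infty
=\sum_{n\ge0}\frac{\l^{2n}}{n!^2}\int_{[0,1]^{2n}}\prod_{j<k}|\tau_j-\tau_k|^{\nu\e_j\e_k}\,d\tau .
\]
\end{Corollary}

The exponent $\nu$ was predicted in \cite{LP}, the logarithm at $\Delta=1$ in \cite{log}, and the amplitude in \cite{LZ}. The case $\Delta=0$ is a free-fermion problem \cite{McCoy}, and constructive renormalization treats the $\s^z$ correlations at small $\Delta$ \cite{BM}. The form factor approach \cite{KKMST} gives detailed asymptotics in a nonzero field, subject to hypotheses on the summation of series. Zero-field form factors are studied in \cite{Kul}. Ryan \cite{Ryan} bounded $G$ between two powers with unspecified exponents. For the random-cluster model with $q=4$, which is closely related to $\Delta=1$, critical exponents and conformal invariance were obtained in \cite{Potts}.

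We rely on one recent result. It is proven in \cite{DKLM} for $\sqrt3\le{\sf c}\le2$, which covers $\frac12\le\Delta\le1$, and in \cite{OAI} for $0<{\sf c}\le2$. Both are preprints.

\begin{GFF}
Let $\mathfrak h$ be the height function, with unit jumps, of the six-vertex model with weights $(1,1,{\sf c})$, in the plane state obtained from balanced tori. For real $F\in C_c^\infty(\mathbb R^2)$ of mean zero, $N^{-2}\sum_zF(z/N)\mathfrak h(z)$ converges in law to a centred Gaussian variable with variance
\[
-\frac1{2\pi\arcsin({\sf c}/2)}\iint F(z)F(z')\log|z-z'|\,dz\,dz'.
\]
\end{GFF}

This theorem concerns the smeared $\s^z$. The operators $\s^\pm$ create vortices of the height function, and they could in principle couple to degrees of freedom that the smeared height does not see. Our task is to exclude this.

Section 2 collects what we need from the Bethe Ansatz. Section 3 turns it into bounds on $\s^\pm$ at all scales. Section 4 constructs and identifies the scaling limit, and Section 5 contains concluding remarks. The analysis of the Bethe states is carried out in Appendices A--C.

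\section{Bethe Ansatz solution}

Let $s(x)=\sinh\g x/\sin\g$ and $s_0=s'(0)$. Then $v=2\pi/s_0$ and $s(x+i)s(x-i)=1+s(x)^2$. We use the Lax operator
\[
\begin{pmatrix}s(\l+i\s^z/2)&i\s^-\\ i\s^+&s(\l-i\s^z/2)\end{pmatrix},\qquad
a(\l)=s(\l+\tfrac i2)^L,\quad \bar a(\l)=s(\l-\tfrac i2)^L,
\]
and conjugate its transfer matrix ${\sf t}(\l)$ to the gauge \eqref{H}. The following facts are standard \cite{KBI}. The ${\sf t}(\l)$ commute, and ${\sf t}(\l)^\dagger={\sf t}(\bar\l)$. Up to scalar factors in each sector of $S^z=\frac12\sum\s^z_j$, ${\sf t}(i/2)$ is the one-site shift and ${\sf t}(0)$ is the six-vertex transfer matrix with weights $(1,1,2\cos\frac\g2)$. An eigenvalue $\Lambda(\l)$ has energy
\begin{equation}\label{E}
E=L\Delta+\frac{2i}{s_0}\Big(\log\frac\Lambda a\Big)'(i/2).
\end{equation}
A Bethe state with roots $\l_1,\dots,\l_M$ obeys the $T$--$Q$ relation
\begin{equation}\label{TQ}
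\Lambda(\l)Q(\l)=a(\l)Q(\l-i)+\bar a(\l)Q(\l+i),\qquad Q(\l)=\prod_js(\l-\l_j).
\end{equation}
Put
\[
\phi(x)=2\arctan(\cot\tfrac\g2\tanh\g x),\qquad \theta(x)=2\arctan(\cot\g\tanh\g x),\qquad K=\theta'/2\pi.
\]
The function $\xi_0(x)=\arctan\sinh\pi x$ solves
\begin{equation}\label{dens}
\xi_0+K*\xi_0=\phi,
\end{equation}
and we set $e_\infty=\Delta-(\pi s_0)^{-1}\int\phi'\xi_0'$.

By the Perron--Frobenius theorem, the sector $S^z=m$ has a unique positive normalized ground state $\O_m$, with energy $E_m=E_{-m}$. Define $f_m=\av{\O_{m+1},\s^+_0\O_m}>0$.

\begin{Proposition}\label{P1}
For $0\le m<L/2$ one has $|E_m-Le_\infty|\le C(m+1)^2/L$. For large $L$,
\[
f_0^2\ge c\,\Psi(L),\qquad f_m^2\le C(m+1)^C\,\Psi(L).
\]
\end{Proposition}

The proof occupies Appendices A--C. The next statement compares $H$ with the six-vertex transfer matrix on all eigenvectors. It is a rigorous form of the inversion-relation argument of \cite{KZ}.

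\begin{Proposition}\label{P2}
For a joint eigenvector put $\o=(E-E_0)/v$. Write $\Lambda(0)/\Lambda_0(0)=\varsigma e^{-\e}$ with $\varsigma=\pm1$, where $\Lambda_0$ belongs to $\O_0$. If $\min(\o,\e)\le c$, then, uniformly as $L\to\infty$,
\[
\e=\o+O(\o^2)+o(1),\qquad \frac{\Lambda(i/2)}{\Lambda_0(i/2)}=\varsigma e^{ip}\quad\text{with}\quad |p|\le\o+O(\o^2)+o(1).
\]
\end{Proposition}

\begin{proof}
The fusion relation \cite{KR} is
\[
\Lambda(x+\tfrac i2)\Lambda(x-\tfrac i2)=(1+s(x)^2)^L(1+Y(x)),\qquad Y=\frac{s^L\Lambda^{(2)}}{(1+s^2)^L}.
\]
Here $\Lambda^{(2)}$ is an eigenvalue of the transfer matrix with spin-1 auxiliary space. At $x=y+\frac i2$ with $y$ real, its Lax operator consists of entries $s(y+\frac{3i}2)$ and of $2\times2$ blocks with diagonal entries $s(y\pm\frac i2)$ and off-diagonal entries $i\sqrt{2\cos\g}$. It is thus $|s(y+\frac{3i}2)|$ times a unitary matrix. Hence $|Y|\le3$ on $\Im x=\pm\frac12$. Since $Y$ has a zero of order $L$ at $0$, the maximum principle gives
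\begin{equation}\label{Y}
|Y(x)|\le3\,|\tanh(\pi x/2)|^L,\qquad|\Im x|\le\tfrac12 .
\end{equation}

For $0<\Im\l\le\frac12$ put
\[
\log\kappa(\l)=\log s(\l+\tfrac i2)+\frac1{2\pi}\int\xi_0'(y)\log\frac{s(\l-y-i)}{s(\l-y)}\,dy.
\]
By \eqref{dens}, $\kappa$ has constant phase on the real axis. After removing this phase it extends by reflection, without zeros, to $|\Im\l|\le\frac12$. Regard $T=\Lambda/\kappa^L$ as a function of $\zeta=\tanh(\pi\l/2)$ in the unit disc. On the circle, $|T|^2=1+Y$. By \eqref{E}, $(E-Le_\infty)/v$ is the outward normal derivative of $\log|T|$ at $\zeta=i$.

As $\log|T|$ grows at most linearly in $\l$, $T$ is a finite Blaschke product times an outer function. Give a zero $\zeta_j$ the mass $-\log|\zeta_j|$, and give the circle the mass density $-\frac1{2\pi}\log|T|$. The total mass is $\e'=-\log|T(0)|$. By \eqref{Y}, the negative part has mass $o(1)$. For the same reason, a compact part of the closed disc that avoids $[-1,1]$ contains no zero for large $L$. The boundary density is exponentially small on such a part, and it vanishes to order $L$ at $\pm i$.

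The Poisson--Jensen formula now gives $E-Le_\infty\ge c\min(\e',1)-o(1)$. So $\e'=o(1)$ for $\O_0$, by Proposition \ref{P1}, and $\e'$ is small under our hypothesis. When $\e'$ is small, all the mass except $o(1)$ lies within $O(\e')+o(1)$ of $\pm1$. Call the two portions $m_\pm$. The same formula gives
\[
\log(\pm T)=-m_+e^{\pi\l}-m_-e^{-\pi\l}+O(\e'^2)+o(1)
\]
on the segment $[0,i/2]$, together with its first derivative. Evaluation at $0$ and $i/2$ proves the claim.
\end{proof}

\section{Correlation inequalities}

\subsection{An exchange inequality}

An \emph{insertion} is an operator $\s^\pm$ at some site and imaginary time. For a set $S$ of insertions, let $\av S\ge0$ be its time-ordered expectation in $\O_m$ or in a Gibbs state. The next lemma combines a Lee--Yang property of the kind found in \cite{Asano} with the exchange inequality for stable polynomials of \cite{Anari}.

\begin{Lemma}
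For distinct $i,j\in S$,
\begin{align}
\sqrt{\av S}&\le\sum_{k\ne i}\sqrt{\av{ik}\av{S\setminus ik}},\label{ex1}\\
\sqrt{\av{ij}\av{S\setminus ij}}&\le\sqrt{\av S}+\sum_{k\ne i,j}\sqrt{\av{jk}\av{S\setminus jk}}.\label{ex2}
\end{align}
\end{Lemma}

\begin{proof}
Call a multi-affine polynomial \emph{stable} if it is identically zero or has no zero with all variables in the open right half-plane. Stability is preserved by limits and by the inversion $P(z)\mapsto zP(1/z)$. It is also preserved by the contraction $P\mapsto(1+\partial_z\partial_w)P|_{z=w=0}$ \cite{LS}.

To an operator $O$ attach the polynomial $\sum\av{A|O|B}z^Aw^B$, where $A,B$ are the sets of up spins. Products and traces are then contractions. The operators $1+h\s^\pm$ give $1+zw+hz$ and $1+zw+hw$, which are stable in $(z,w,h)$.

The imaginary-time evolution of one bond for time $\tau$ has weights $w_a=e^{-\tau\Delta}$, $w_b=e^{\tau\Delta}\sinh2\tau$ and $w_c=e^{\tau\Delta}\cosh2\tau$. After inversion of $w_1,w_2$ its polynomial is
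\[
w_a(z_1z_2+w_1w_2)+w_b(z_1w_1+z_2w_2)+w_c(z_1w_2+z_2w_1).
\]
For $|\Delta|\le1$ the three weights obey the triangle inequalities, so this quadratic form has exactly one positive eigenvalue. A zero $x+iy$ with $x$ in the positive orthant would give two vectors that are orthogonal and positive for the form. Hence the form is stable.

The vector $\O_m$ is a limit of evolved elementary symmetric polynomials, which are stable. By Trotter's formula, $\sum_{A\subset S}\av Ah^A$ is therefore stable.

Now let $\sum_{A\subset S}c_Ah^A$ be any even stable polynomial with $c_A\ge0$ and $c_\emptyset c_S>0$. Put $h_i=1$ and $h_k=tu_k$ with $u_k>0$. The resulting polynomial in $t$ has odd degree and roots $-\zeta_l$ with $\Re\zeta_l\ge0$. One root is real, so $(\sum\zeta_l)(\sum1/\zeta_l)\ge1$. In terms of coefficients,
\[
\Big(\sum_kc_{ik}u_k\Big)\Big(\sum_kc_{S\setminus ik}/u_k\Big)\ge c_\emptyset c_S .
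\]
The infimum over the $u_k$ gives \eqref{ex1}. Inverting $h_i$ and $h_j$ first gives \eqref{ex2}.
\end{proof}

\subsection{Bounds at the scale of the ring}

We use two classical facts. The first is Gaussian domination \cite{DLS}: for real $g_j$,
\begin{equation}\label{GD}
H-E_0\ge\Delta\sum_j(g_{j-1}+2g_j+g_{j+1})\s^z_j-2\Delta\sum_jg_j^2 .
\end{equation}
Constant $g$ gives $E_m-E_0\ge8\Delta m^2/L$. The second is the Lieb--Robinson bound \cite{LR}: spin operators at distance $r\ge1$ and time separation $|t|\le cr$ have a commutator of norm at most $C|t|e^{-cr}$.

Put $G_m(x,\tau)=\av{\O_m,\s^-_xe^{-\tau(H-E_m)}\s^+_0\O_m}$ and $G^L(\tau)=G_0(0,\tau)$. Apply \eqref{ex1} and \eqref{ex2} in the state $\O_{m+1}$ to these two insertions, together with a $\s^-$ in the remote past and a $\s^+$ in the remote future. In the limit one finds
\begin{equation}\label{tel}
\Big|\sqrt{G_{m+1}(x,\tau)}-\sqrt{G_m(x,\tau)}\Big|\le f_m\,e^{-\tau(E_{m+1}-E_m)/2}.
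\end{equation}
Letting $\tau\to\infty$ shows that $E_m$ is convex. Hence $E_{m+1}-E_m\ge c(m+1)/L$ for $m\ge0$. Since $G_{L/2}=0$, we may sum \eqref{tel} over $m\ge0$. Proposition \ref{P1} then gives
\begin{equation}\label{ring1}
G_0(x,\tau)\le C\Psi(L)(1+L/\tau)^Ce^{-c\tau/L}.
\end{equation}

We also need
\begin{equation}\label{ring2}
G_0(x,0)\le C\Psi(L)\qquad(L/4\le x\le3L/4).
\end{equation}
Write $G_0(x,\tau)=\int e^{-\o\tau}d\mu_x(\o)$. Then $|\mu_x|\le\mu_0$, and $\mu_0([0,\o])\le C\Psi(L)(1+\o L)^C$ by \eqref{ring1}. By spin reversal, $\av{[\s^-_x(t),\s^+_0]}=-2i\int\sin\o t\,d\mu_x$. Integrate this against $\chi(t/L)/\pi t$, where $\chi$ is a smooth even cutoff that has small support and equals $1$ near $0$. The left side gives $O(e^{-cL})$. On the right, $\int\chi(t/L)\frac{\sin\o t}{\pi t}dt=1+O((1+\o L)^{-n})$ for every $n$. This proves \eqref{ring2}.

The next lemma is a lower bound. Its proof adapts the uncertainty argument of \cite{PS}.

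\begin{Lemma}\label{MW}
For every $A>0$ there is $\d>0$ such that $G^L(\d L)\ge A\Psi(L)$ for all large $L$.
\end{Lemma}

\begin{proof}
Let $R_k=\sum_j\cos(kj+\varphi)\s^z_j$ with $2\pi/L\le k\le\pi/2$, and let $\Phi=R_k\O_m$ with $m\in\{0,1\}$. A double commutator gives $\av{\Phi,(H-E_m)\Phi}\le CLk^2$. By \eqref{GD}, $\pm R_k\le t(H-E_0)+CL/t$ for all $t>0$. Test this on $\O_m\pm\Phi/\|\Phi\|$ and optimize in $t$. The result is $\|\Phi\|^2\le C(1+L^2k^2/\|\Phi\|^2)$, so $\|\Phi\|^2\le CLk$.

Points have zero $H^{1/2}$-capacity. So for any $\kappa>0$ there is a smooth $g$ on $\mathbb R/\mathbb Z$, of mean zero and equal to $1$ near $0$, with $\sum|n||\hat g_n|^2\le\kappa$. Then $R=\frac12\sum g(j/L)\s_j^z$ satisfies $\|R\O_m\|^2\le C\kappa+o(1)$.

Let $O=\int\chi(t)\s^+_0(Lt)\,dt$, where $\chi\ge0$ is smooth, has integral $1$ and has small enough support. Then $[R,O]=O+o(e^{-c_\kappa L})$ and $|\av{\O_1,O\O_0}|\ge f_0/2$. Therefore
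\[
\max(\|O\O_0\|^2,\|O^\dagger\O_1\|^2)\ge c\,\Psi(L)/\kappa .
\]
These squared norms are integrals of $|\hat\chi(\o L)|^2$ against the spectral measures of $G_0(0,\cdot)$ and $G_{-1}(0,\cdot)$. By \eqref{tel}, $G_{-1}\le2G_0+C\Psi(L)$ for $\tau\le L$. By \eqref{ring1}, frequencies $\o>1/\d L$ contribute at most $\Psi(L)$ when $\d$ is small. Hence $G^L(\d L)\ge(c/\kappa-C)\Psi(L)$.
\end{proof}

\subsection{Comparison of different lengths}

On the ring of length $L$ let $n_L(\ell,\tau)=\|e^{-\tau(H-E_0)/2}\s_0^+e^{-\ell(H-E_0)/2}\|$. Clearly $n_L(\ell,\tau)^2\ge G^L(\tau)$.

\begin{Lemma}\label{cmp}
For large even $L$, even $L'\ge2L/3$ and $0<\tau\le\ell\le L$,
\[
n_{L'}(\ell,\tau)\le e^{C\ell/L}\Big(\sqrt{G^L(\tau)}+C(L/\ell)^C\sqrt{\Psi(L)}\Big).
\]
\end{Lemma}

\begin{proof}
Let $Y=e^{-\ell H/2}\s^-_0e^{-\tau H}\s_0^+e^{-\ell H/2}\ge0$ and $\beta=k(\ell+\tau)$. Cut the ring $L'$ into a segment of $L/2$ sites with site $0$ in its middle, and a complement of $n'=L'-L/2\ge L/6$ sites. Reverse the spins of the complement. The couplings across the cuts then take the form $-O\otimes O$, with real $O\in\{\sqrt2\s^\pm,\sqrt\Delta\s^z\}$.

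Expand in these couplings and apply the Cauchy--Schwarz inequality, as in the reflection positivity argument of \cite{DLS}. With $Z_L={\rm tr}_L\,e^{-\beta H}$, this gives
\[
({\rm tr}_{L'}Y^k)^2\le Z_{2n'}\,Z_L\,\av S_{L,\beta}.
\]
Here $S$ consists of the $2k$ insertions of $Y^k$ and their mirror images, which carry the opposite signs.

Iterating \eqref{ex1} gives $\sqrt{\av S}\le\prod_i\sum_j\sqrt{\av{ij}}$, where $i$ runs over the $2k$ insertions $\s^+$ and $j$ over the insertions $\s^-$. At fixed $L$ the functions $\av{ij}$ decay exponentially in time, uniformly in $\beta$. So as $k\to\infty$ each sum converges to its ground-state value. One term is $\sqrt{G^L(\tau)}$, and one is bounded by \eqref{ring2}. The others have time separation at least $\ell$ and are summed with \eqref{ring1}. Finally, $|2E_0(L')-E_0(L)-E_0(2n')|\le C/L$ by Proposition \ref{P1}. Taking roots of order $4k$ finishes the proof.
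\end{proof}

\begin{Proposition}\label{P3}
For $0<\ell\le L$ one has $n_L(\ell,\ell)^2\le C\Psi(\ell)$. For large $\tau$ and $L\ge C\tau$ one has $G^L(\tau)\asymp\Psi(\tau)$.
\end{Proposition}

\begin{proof}
The first bound is trivial for bounded $\ell$. Otherwise use Lemma \ref{cmp} with reference length $2\lceil\ell/2\rceil$, and \eqref{ring1}.

For the lower bound let $L_1=2\lceil\tau/2\d\rceil$, where $\d$ is taken from Lemma \ref{MW} and decreased if necessary. Let $L_{k+1}=2\lfloor2L_k/3\rfloor$, and shorten the last step so that the sequence ends at $L$. Apply Lemma \ref{cmp} to each pair $(L_k,L_{k+1})$ with $\ell=L_{k+1}/k^2$. The exponents $C/k^2$ are summable, and so are the errors $k^C\sqrt{\Psi(L_{k+1})}$. Therefore
\[
\sqrt{A\Psi(L_1)}\le\sqrt{G^{L_1}(\tau)}\le C\sqrt{G^L(\tau)}+C\sqrt{\Psi(L_1)},
\]
with $C$ independent of $A$. Choose $A=4C^2$.
\end{proof}

\section{The scaling limit}

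\subsection{Limit fields}

We take $L\to\infty$ and then $N\to\infty$ along arbitrary ultrafilters, and show that the result does not depend on them. Put $\Hh=N(H-E_0)/v$. Consider bounded families of vectors whose $\Hh$-spectrum lies in a fixed bounded interval. With the limiting scalar product they give, after completion, a Hilbert space with vacuum $\O$ and Hamiltonian $\Hh\ge0$. By Proposition \ref{P2}, the shifts by $2\lfloor Nx/2\rfloor$ sites converge to a group $e^{-ixP}$ with $|P|\le\Hh$.

Define
\[
V^\pm=\frac{\s^\pm_0}{\sqrt{G^L(N/v)}},\qquad\rho(g)=\frac12\sum_jg(j/N)\s^z_j .
\]
The operators $\s_1^\pm$ give a second, \emph{odd} species of fields $V^\pm$, which is treated in the same way. Proposition \ref{P3} and \eqref{GD} give, for $0<\d\le1$,
\begin{equation}\label{Hb}
\|e^{-\d\Hh}V^\pm e^{-\d\Hh}\|\le C\d^{-\nu/2},\qquad\pm\rho(g)\le C_g(1+\Hh),
\end{equation}
where $C_g$ is a Schwartz seminorm. The fields thus have limits as quadratic forms.

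After smearing in space-time with a Schwartz function, their blocks between unit energy windows at $E$ and $E'$ have norm $O((1+E+E')(1+|E-E'|)^{-n})$ for every $n$, uniformly in $N$. So the smeared fields preserve the vectors with bounded energy moments, and the lattice correlation functions converge to those of the limit fields. From now on we restrict to the closed subspace that these fields generate from $\O$.

By the Lieb--Robinson bound the fields commute for $|x-x'|>u|t-t'|$, with some $u\ge1$. The Reeh--Schlieder argument \cite{SW} uses only this locality and the spectrum condition. It gives:

\medskip\noindent{\bf(RS)} {\it A polynomial in compactly smeared fields that annihilates $\O$ is zero.}

\subsection{The current}

Let $\hat{\sf t}={\sf t}(0)/\Lambda_0(0)$. On the cylinder, the six-vertex correlations of the variables $\rho(g)$ in different rows are
\[
\av{\rho(g_1)\hat{\sf t}^{\,n_1}\rho(g_2)\hat{\sf t}^{\,n_2}\cdots}.
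\]
By Proposition \ref{P2}, $\hat{\sf t}^{\,n}=\varsigma^ne^{-n\Hh/N}+o(1)$ on vectors of bounded energy, for $n=O(N)$. The same proposition and \eqref{Hb} make the high energies negligible. In the limit $\varsigma$ is the one-site shift, which commutes with $\rho(g)$ and fixes $\O$. So the correlations converge to $\av{\rho(g_1)e^{-\tau_1\Hh}\rho(g_2)\cdots}$.

They are also uniformly integrable. Indeed, a double commutator shows that the normalized vector $e^{t\rho(g)/2}\O_0$ has mean energy $\av\Hh\le C_gt^2$. Then \eqref{Hb} gives $|\partial_t\log\av{e^{t\rho(g)}}|\le C_g(1+t^2)$.

We may therefore take moments in the free field theorem, in which $\arcsin({\sf c}/2)=\pi\nu/2$. Since $\s^z$ is the gradient of $\mathfrak h$, the vacuum correlation functions of $\rho$ are those of
\begin{equation}\label{free}
\rho(x,t)=\int dk\,\sqrt{\frac{|k|}{8\pi^2\nu}}\left(\an(k)e^{ikx-i|k|t}+{\rm h.c.}\right),\qquad[\an(k),\an^\dagger(k')]=\d(k-k').
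\end{equation}
By (RS), the wave equation and the commutation relations hold as operator identities. Hence \eqref{free} holds on the whole space.

Fix $\kappa>0$, and let $\mathcal H'$ be the joint kernel of the $\an(k)$ with $|k|>\kappa$. The space factorizes as ${\rm Fock}\otimes\mathcal H'$. Otherwise a vector of nearly minimal energy in the orthogonal complement would lie in $\mathcal H'$. The operators $\Hh$ and $P$ are sums of their free parts and of operators on $\mathcal H'$ with $|P'|\le H'$. In particular,
\begin{equation}\label{Sug}
\Hh\ge\int|k|\,\an^\dagger(k)\an(k)\,dk.
\end{equation}

\subsection{Commutator of the current with the spin}

The strategy follows the operator solution of the Thirring model \cite{DFZ}, where such a commutator is postulated. Here it has to be proven. Let $\Phi(\d)=e^{-\d\Hh}V^+\O$.

For $\psi$ of bounded energy, $\av{\psi,[\rho(x,t),V^+]\O}$ solves the wave equation, and its Cauchy data are supported at $x=0$. By conservation of $S^z$, its integral over $x$ is $\av{\psi,V^+\O}$ at all times. It therefore equals
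\[
p_+(-i\partial_x)\d(x-t)+p_-(-i\partial_x)\d(x+t),
\]
where $p_\pm$ are polynomials and $p_+(0)+p_-(0)=\av{\psi,V^+\O}$. By \eqref{Sug} and \eqref{Hb},
\[
\int|p_{{\rm sgn}\,k}(k)|^2e^{-2\d|k|}dk\le C_\psi\av{\Phi(\d),\Hh\Phi(\d)}\le C_\psi\d^{-1-\nu}.
\]
As $\nu<2$, the polynomials are constant. With $\alpha(k)=\sqrt{\nu/2|k|}$ this means
\begin{equation}\label{coh}
\an(k)\Phi(\d)=\alpha(k)e^{-\d|k|}\big(\Phi(\d)\pm\Phi'(\d)\big),\qquad\pm k>0,
\end{equation}
for some vectors with $\Phi'(\d+\d')=e^{-\d'\Hh}\Phi'(\d)$. Inserting \eqref{coh} in \eqref{Sug} gives
\begin{equation}\label{mono}
-\frac d{d\d}\left(\d^\nu\|\Phi\|^2\right)\ge\nu\,\d^{\nu-1}\|\Phi'\|^2 .
\end{equation}
The $\an(k)$ commute with each other, so $\Phi'$ obeys a relation of the same form \eqref{coh}. Hence $\d^\nu\|\Phi'\|^2$ is nonincreasing. If $\Phi'\ne0$, then \eqref{mono} forces $\d^\nu\|\Phi\|^2\to\infty$ as $\d\to0$. This contradicts \eqref{Hb}, so $\Phi'=0$.

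The same argument applies to $V^-$. By (RS) we obtain the operator identities
\begin{equation}\label{comm}
[\rho(x,t),V^\pm]=\pm\tfrac12\big(\d(x-t)+\d(x+t)\big)V^\pm,\qquad[\an(k),V^\pm]=\pm\alpha(k)V^\pm .
\end{equation}

\subsection{Correlation functions in imaginary time}

For $z=(x,\d)$ put $V^\pm(z)=e^{-\d\Hh-ixP}V^\pm e^{\d\Hh+ixP}$. For a cluster $A$ of signed points with $0<\d_1<\dots<\d_n$, let $\Phi_A=V^{\e_1}(z_1)\cdots V^{\e_n}(z_n)\O$. By \eqref{comm}, $\Phi_A$ is a coherent state. It factorizes as $e^{\an^\dagger(\alpha_A)}\O\otimes w_A^\kappa$, where $\alpha_A=\alpha\sum_j\e_je^{-\d_j|k|-ikx_j}$. As $\kappa\to0$,
\[
\int_{|k|>\kappa}\alpha(k)^2e^{-\d|k|+ikx}dk=-\frac\nu2\log(x^2+\d^2)+{\rm const}(\kappa)+o(1).
\]
Let $W$ be a time-ordered correlation function divided by $\prod_{j<k}|z_j-z_k|^{\nu\e_j\e_k}$. Write $\bar A$ for the cluster reflected in time, with reversed signs. The last formula shows that $W(\bar A\cup A')$ is a positive semidefinite kernel on clusters of a given total charge. We denote the corresponding vectors by $w_A$. Our aim is $W\equiv1$.

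\emph{Two points of the same species.} In this case $W$ is a limit of Laplace--Fourier transforms of positive measures on the cone $|k|\le\o$. Hence
\[
W(x,\d)=\int e^{-\d\o+ikx}\,d\varpi(\o,k),
\]
where $\varpi\ge0$ is supported in the cone and is even in $k$. By \eqref{Hb}, $W(0,\d)$ is bounded, so $\varpi$ is finite.

In real time the free factor $(x^2-t^2)^{-\nu/2}$ is regular and even in $t$ for $|x|>u|t|$. Locality and spin reversal then show that the continuous function
\[
\mathcal C(x,t)=\int\sin\o t\,\cos kx\,d\varpi
\]
vanishes there. Since $\mathcal C(0,0)=0$, we get $\int\mathcal C(x,t)e^{-x^2}dx=o(t)$. Integration in $t$ gives
\[
\int\frac{1-\cos\o t}{\o}\,e^{-k^2/4}\,d\varpi=o(t^2).
\]
By Fatou's lemma $\varpi$ is concentrated at $\o=0$, and hence at the origin. Our normalization gives $W\equiv1$. This step is a variant of Wightman's theorem that a local field cannot be defined at a point \cite{W}.

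It follows that $w_A$, for a single point, is a unit vector independent of the position. The two-point function $W$ between different species is therefore a constant $c_0\in[0,1]$.

\emph{Clustering.} Take two opposite charges at distance $r$, and let all other distances be of order $R\gg r$. Apply \eqref{ex1} and \eqref{ex2} to this pair, and bound the remaining terms by iterating \eqref{ex1}. As $R/r\to\infty$ this gives
\begin{equation}\label{clus}
W=W({\rm pair})\,W({\rm rest})+o(1).
\end{equation}

\emph{Induction.} We claim that $w_A$ is a unit vector independent of the positions, for each fixed sequence of signs and species. Let $A=(z_1,B)$ and $A'=(z_1',B')$ have the same sequence, and assume the claim for $B$. Cut the time axis between $z_1'$ and $B'$. This exhibits $W(\bar A\cup A')$ as a scalar product with $w_{B'}$, so it does not depend on the positions in $B'$. The same holds for $B$. Dilate $B$ and $B'$ to infinity. Then \eqref{clus} gives $W(\bar A\cup A')=1$, which proves the claim.

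Every $W$ is thus constant for a given time-ordered sequence of labels. Such a sequence always has two adjacent opposite charges, so \eqref{clus} expresses $W$ as a power of $c_0$. Consider the sequence $(+{\rm even},-{\rm odd},+{\rm odd},-{\rm even})$. Contracting the first pair gives $c_0^2$, and contracting the middle pair gives $1$. Hence $c_0=1$ and $W\equiv1$.

This proves (a), with the normalization $G^L(N/v)$. Statement (b) follows, because the limiting distributions are boundary values of the analytic continuations of the functions in (a).

\subsection{Equal times}

Split the distribution $\d(t)$ into its positive and negative frequency parts. Multiply both by a smooth cutoff that has small support and equals $1$ near $0$. Smearing in time with the two resulting distributions gives, on the lattice,
\[
V=V^\uparrow+V^\downarrow .
\]
Near a configuration with distinct $x_j$ and $t_j=0$, the pieces attached to different points commute up to errors exponentially small in $N$. We can thus move every $V^\downarrow$ to the right and every $V^\uparrow$ to the left.

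By \eqref{Hb}, the block of $V^\downarrow$ from energy $E'$ to energy $E$ is
\[
O\big((1+E+E')(1+(E-E')_+)^{-n}\big)\quad\text{for every } n.
\]
The same holds for $(V^\uparrow)^\dagger$. Products of these operators applied to the vacuum therefore have uniformly bounded energy moments. So the lattice correlation functions are equicontinuous in $(x_j,t_j)$ on each parity class of sites, and (b) implies (c).

For $n=1$, (c) says that $G(N)/G^L(N/v)\to1$. We may thus normalize by $G(N)$, and Proposition \ref{P3} gives $G(N)\asymp\Psi(N)$. The Theorem is proven.

\begin{proof}[Proof of the Corollary]
At finite $L$ the left side is an even entire function $\sum a_n\l^{2n}$ of exponential type. By the stability shown in Section 3.1, it has no zeros in $\Re\l>0$. Hence it equals $\prod_j(1+\l^2/\l_j^2)$ with real $\l_j$, and $a_n\le a_1^n/n!$. By \eqref{ex1} and Proposition \ref{P3}, the integrand of $a_n$ is at most a finite sum, over pairings, of products of factors $C|\tau_j-\tau_k|^{-\nu}$. These are integrable because $\nu<1$. Part (a) and dominated convergence finish the proof.
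\end{proof}

\section{Conclusions}

For $0<\Delta\le1$ the transverse spins of the infinite chain converge to free-boson vertex operators, and \eqref{free} and \eqref{comm} give their joint law with the smeared $\s^z$. The essential information from the Bethe states is the order of magnitude of the matrix elements $f_m$. It shows that the current accounts for the whole decay of the spin correlation, and locality then excludes any further degree of freedom.

Three questions are not settled here. We have not shown that $G(N)/\Psi(N)$ converges, as predicted in \cite{log,LZ}. The range $\Delta<0$ is not covered, since our reflection argument requires $\Delta\ge0$. Finally, we have not treated the scaling limit near an end of the open chain of \cite{Zhang}.

\appendix
\section{Bethe roots}

Put $q=\pi/2\g$. Then $\hat K(\o)=\sinh(q-1)\o/\sinh q\o\ge0$. Define $\R$ by
\[
\hat\R=\frac{\hat K}{1+\hat K}=\frac1{2\cosh(\o/2)}\cdot\frac{\sinh(q-1)\o}{\sinh(q-\frac12)\o}.
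\]
Both factors are transforms of even nonnegative functions that decrease in $|x|$, and the second factor is at most $e^{-|\o|/2}$. So $\R$ is even, nonnegative and decreasing in $|x|$, with $\int\R\le\frac12$ and $\R(0)\le\frac{\log2}\pi$. It is analytic, and integrable along horizontal lines, for $|\Im x|<1$.

For $M=L/2-m\ge1$ we consider real solutions $\l_1<\dots<\l_M=b$, symmetric about $0$, of the Bethe Ansatz equations
\begin{equation}\label{BAE}
\xi(\l_j)=2\pi\Big(j-\frac{M+1}2\Big),\qquad\xi(x)=L\phi(x)-\sum_k\theta(x-\l_k).
\end{equation}
Put $I=[-b,b]$, $D=L\xi_0'$ and $B(x)=2\pi\#\{j:\l_j<x\}-\pi M-\xi(x)$. By \eqref{dens},
\begin{equation}\label{NL}
\xi=L\xi_0-\R*B .
\end{equation}
The continuation argument below goes back to \cite{YY}, where related estimates can be found.

\begin{Lemma}\label{roots}
$\O_m$ is the Bethe state of such a solution, and
\[
|B|\le C(m+1),\qquad\xi'\ge D-4\log2\ \text{ on }\mathbb R,\qquad\pi\le D(b)\asymp m+1 .
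\]
The roots $\mu_1<\dots<\mu_{M-1}$ of $\O_{m+1}$ strictly interlace the $\l_j$.
\end{Lemma}

\begin{proof}
Suppose that $\xi'\ge0$ on $I$. Then $|B|\le\pi$ on $I$, and $B(b+)=\pi$. Let $Z(x)=2L\arctan e^{-\pi x}$, so that $2Z\le D\le\pi Z$ for $x\ge0$. Since $B$ is odd, for $x>b$ we have
\[
B(x)=-\pi m+Z(x)+\int_0^\infty\big(\R(x-y)-\R(x+y)\big)B(y)\,dy .
\]
The kernel is nonnegative and has mass at most $\frac12$. Taking the supremum gives
\[
\pi\le\sup_{y>0}B\le2(Z(b)-\pi m).
\]
Taking the infimum gives $B\ge-\max(\pi,2\pi m)$ on $y>0$. Evaluation at $b+$ then gives $Z(b)\le2\pi(m+1)$. This proves the first and third bounds.

Let $B_0$ equal $B$ on $I$ and $\pi\,{\rm sgn}\,x$ elsewhere. Then
\[
\xi'=D-\R'*B_0+\R*(1_{I^c}\xi'),\qquad |\R'*B_0|\le2\pi\R(0)\le2\log2 .
\]
So the negative part of $\xi'$ is at most $4\log2$, and the second bound follows. As $\pi>4\log2$, we conclude that $\xi'\ge c>0$ on $I$.

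At $\g=\pi/2$ we have $\xi=L\xi_0$, and \eqref{BAE} gives the Fermi sea, which is $\O_m$. The Jacobian matrix $\xi'(\l_j)\d_{jk}+2\pi K(\l_j-\l_k)$ is positive definite. The bounds above keep the roots bounded and distinct. So the solution continues to $\g=0$. Its Bethe vector is nonzero by Gaudin's norm formula. It remains the ground state, because the lowest eigenvalue in the sector is always simple.

Let ${\sf P}(x)=\prod_ks(x-\mu_k)$ and $X=Q/{\sf P}$. Interlacing is strict at $\g=\pi/2$. As long as it holds weakly, partial fractions give
\begin{equation}\label{X}
X(x)=s(x)-\sum_k\frac{w_k}{s(x-\mu_k)},\qquad w_k\ge0 .
\end{equation}
Hence $\Im X>0$ for $0<\Im x<2q$. At a common root $x$, the two $T$--$Q$ relations would give $X(x+i)=X(x-i)$, that is, $\Im X(x+i)=0$. So interlacing stays strict.
\end{proof}

By \eqref{NL}, the function $\R*B$ and its derivatives are $O(m+1)$ for $|\Im x|\le\frac34$. Write $d=b-|\Re x|$. Consequently,
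\begin{equation}\label{xi}
\xi'\asymp D\asymp(m+1)e^{\pi d},\qquad|\xi''|\le CD\qquad(d\ge-0.01),
\end{equation}
where the bound on $\xi''$ holds for $|\Im x|\le\frac14$, with $D$ evaluated at $\Re x$. The same bounds hold for the function $\xi_\mu$ of the $\mu_k$. We write $\xi_\l$ for $\xi$ when both occur.

From $E_m=L\Delta-\frac2{s_0}\sum\phi'(\l_j)$ and \eqref{NL} one obtains
\[
E_m=Le_\infty+\frac1{\pi s_0}\int\xi_0''B\,dx .
\]
The integral outside $I$ is $O((m+1)^2/L)$. On $I$ we have $B\,dx=dB_1/\xi'$, where $B_1=(\pi^2-B^2)/2$ is continuous and bounded. Moreover $\xi_0''/\xi'=-\frac\pi L\tanh(\pi x)\,D/\xi'$ has total variation $O(1/L)$, because $(D/\xi')'=O((m+1)/D)$. Integration by parts proves the first claim of Proposition \ref{P1}.

\section{An exact formula for the matrix element}

Let $p(x)=\Im(-1/s(x+i))=\cosh\g x/(1+s(x)^2)$. The function $\p=s_0p/\pi$ is a probability density that decreases in $|x|$, with $\hat\p(\o)=\cosh(q-1)\o/\cosh q\o$. Define
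\begin{gather*}
h(x)=\Im X(x+i)=\cosh\g x+\sum_kw_k\,p(x-\mu_k),\\
\vartheta(x)=\arg X(x+i)=\tfrac12\big(\pi+\xi_\l(x)-\xi_\mu(x)\big),\qquad \Xi=\Lambda_\l/\Lambda_\mu,\qquad J=|\Xi|\sin\vartheta .
\end{gather*}
Let $\psi$ solve the linear system
\begin{equation}\label{psi}
h(\mu_k)\psi_k-\sum_lw_l\,p(\mu_k-\mu_l)\psi_l=\sinh\g\mu_k ,
\end{equation}
whose matrix is diagonally dominant. Put $n_k=\pi w_k/(s_0h(\mu_k))$ and
\begin{gather*}
\Gamma=\cos\frac\g2\Big(1+\sin\g\sum_k\frac{w_k\psi_k\,s(\mu_k)}{|s(\mu_k+i/2)|^2}\Big),\\
\mathcal D_*=\det\big(\d_{kl}-\p(\mu_k-\mu_l)n_l\big),\qquad
\mathcal D_\l=\det\Big(\d_{jk}+\frac{2\pi K(\l_j-\l_k)}{\xi_\l'(\l_k)}\Big).
\end{gather*}
Define $\mathcal D_\mu$ in the same way as $\mathcal D_\l$. We shall prove
\begin{equation}\label{ff}
f_m^2=2\,\Gamma^2\,\frac{\prod_kJ(\mu_k)}{\prod_jJ(\l_j)}\,\frac{\mathcal D_*^2}{\mathcal D_\l\mathcal D_\mu}.
\end{equation}
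The method is the extraction of a Cauchy determinant, as in \cite{KKMST}.

Let $r(x)=\cosh\g x/s(x)$, and for $y\in\{\mu_1,\dots,\mu_{M-1},i/2\}$ put
\begin{align*}
{\sf M}_j(y)={}&a(y)Q(y-i)\,[r(y-\l_j)-r(y-\l_j-i)]\\
&+\bar a(y)Q(y+i)\,[r(y-\l_j)-r(y-\l_j+i)].
\end{align*}
At $\l=i/2$ the creation operator is $\s^-$ times the shift. Slavnov's scalar product and Gaudin's norm formula \cite{KBI,KMT} therefore give
\begin{equation}\label{Sl}
f_m^2=\frac{|\det{\sf M}|^2}{|{\sf P}(\frac i2)|^2\,\mathcal D_\l\mathcal D_\mu}
\prod_j\frac{s_0}{|Q(\l_j+i)|\,\xi'_\l(\l_j)}\prod_k\frac{s_0}{|a(\mu_k)^2\,{\sf P}(\mu_k+i)|\,\xi'_\mu(\mu_k)} .
\end{equation}

For real $c_j$ let $\varphi(x)=\sum c_jr(x-\l_j)$ and $\Sigma=\sum c_j$. Comparison of poles and asymptotics gives
\[
X\varphi=\Sigma\cosh\g x-\sum_k\frac{w_k\varphi(\mu_k)}{s(x-\mu_k)} .
\]
Using the Bethe equations for the $\mu_k$, we find
\begin{align*}
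\sum_jc_j{\sf M}_j(\mu_k)=-2i\,a(\mu_k){\sf P}(\mu_k-i)\Big[&h(\mu_k)\varphi(\mu_k)-\sum_lw_lp(\mu_k-\mu_l)\varphi(\mu_l)\\
&-\Sigma\sin\g\,\sinh\g\mu_k\Big].
\end{align*}
Since $X(i/2)$ is imaginary, we also have
\[
\Big|\sum_jc_j{\sf M}_j(\tfrac i2)\Big|=2\,\big|{\sf P}(\tfrac i2)\big|\,\big|\Re(X\varphi)(\tfrac i2)\big|.
\]
If $\Sigma=1$ and all the brackets vanish, then $\Re(X\varphi)(i/2)=\Gamma$.

The map $(c_j)\mapsto(\varphi(\mu_k),\Sigma)$ is a Cauchy matrix with one point at infinity. Its determinant has modulus $(\prod w_k\prod\tilde w_j)^{-1/2}$, where $\tilde w_j=s_0|{\sf P}(\l_j)/Q'(\l_j)|$. Thus
\begin{equation}\label{dM}
|\det{\sf M}|=\frac{2\,|\Gamma\,{\sf P}(i/2)|\,\mathcal D_*}{(\prod w_k\prod\tilde w_j)^{1/2}}\prod_k2\,|a(\mu_k){\sf P}(\mu_k+i)|\,h(\mu_k).
\end{equation}
Finally, evaluate both $T$--$Q$ relations at both sets of roots. This gives
\begin{equation}\label{Xi}
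|\Xi(\mu_k)|=\frac{2s_0h(\mu_k)}{w_k\,\xi_\mu'(\mu_k)},\qquad
\frac1{|\Xi(\l_j)|}=\frac{2s_0h(\l_j)}{|X(\l_j+i)|^2\,\tilde w_j\,\xi'_\l(\l_j)} .
\end{equation}
Insert \eqref{dM} and \eqref{Xi} in \eqref{Sl}, and use $\prod_k|Q(\mu_k+i)|=\prod_j|{\sf P}(\l_j+i)|$. The result is \eqref{ff}.

\section{Asymptotics of the matrix element}

For $m>\sqrt L$ the bound in Proposition \ref{P1} follows from $f_m\le1$. We assume $m\le\sqrt L$. Then $e^{\pi b}\asymp L/(m+1)$ is large.

\subsection{The functions $\Xi$, $\vartheta$ and $h$}

\begin{Lemma}\label{est}
On $I$ the following estimates hold.
\begin{itemize}
\item[(i)] $c\le\vartheta\le\pi-c$.
\item[(ii)] The supremum and total variation of $\log|\Xi|$ are $O(\log(m+2))$, and $\log|\Xi|=O(e^{-d})$ for $d\ge C$.
\item[(iii)] $|\vartheta-\frac\pi2|+|\vartheta'|\le C/(1+d)$.
\item[(iv)] $h\asymp e^{\g b}$ if $\g>0$, and $h\asymp\sqrt{b(1+d)}$ if $\g=0$.
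\end{itemize}
\end{Lemma}

\begin{proof}
(i) The function $\arg X$ is positive and harmonic in $0<\Im z<2q$. Its boundary value is $\pi$ on each interval $(\mu_{j-1},\l_j)$, and $\xi_\l$ increases by $2\pi-2\vartheta(\mu_{j-1})$ across that interval. Suppose $\vartheta(x)$ is very small. By Harnack's inequality $\vartheta\le\pi/2$ on a window in $I$ of fixed large length containing $x$. By \eqref{xi}, the intervals $(\mu_{j-1},\l_j)$ in this window have total length at least $c$. This forces $\vartheta(x)\ge c$. The upper bound follows from $\vartheta(-x)=\pi-\vartheta(x)$.

(ii) By \eqref{TQ},
\begin{equation}\label{Xi2}
\Xi(z)=\frac{X(z-i)}{X(z)}\cdot\frac{1+(-1)^Me^{i\xi_\l(z)}}{1-(-1)^Me^{i\xi_\mu(z)}} .
\end{equation}
Consider the rectangle $d>-c/(m+1)$, $|\Im z|<c$. By \eqref{xi}, both exponentials have modulus less than $1$ in its upper half. On its real segment neither eigenvalue vanishes. Indeed $\xi_\l(b)=\pi(M-1)$ and $\xi_\mu(b)=\pi M-2\vartheta(b)$, so by (i) neither function reaches its next Bethe level.

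So $U=\log(\pm\Xi)$ is analytic in the rectangle and real on the axis. By \eqref{Xi2}, its imaginary part is bounded. Hence
\begin{equation}\label{U}
|U'(x)|\le C+\frac{C}{d+1/(m+1)}.
\end{equation}

For $0<y\le\frac34$ we have $|e^{iL\xi_0(x+iy)}|\le e^{-cyD}$ and $|\Im\R*B|\le C(m+1)y$. So both exponentials in \eqref{Xi2} are at most $e^{-cyD}$ when $d\ge C$. Thus $U$ extends to the region $d\ge C$, $|y|\le\frac34$, still with bounded imaginary part.

On $y=\frac12$ we have $|X(z-i)|=|X(z)|$, so $\Re U=O(e^{-cD})$ there. It follows that $U$ is bounded for $d\ge C+1$, $|y|\le\frac58$. Comparison with the harmonic function $e^{-b}\cosh x\cos y$ gives $\Re U=O(e^{-d})$ for $|y|\le\frac12$. Hence $U$ and $U'$ are $O(e^{-d})$ near the real axis. Together with \eqref{U}, this proves (ii).

(iii) The three circles theorem gives $U=O(e^{-cd})$ on $y=\frac12$. By \eqref{Xi2} and continuity from $x=0$,
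\[
\arg X(x+\tfrac i2)-\tfrac\pi2=O(e^{-cd})\quad\text{on }I .
\]
If $\g>0$, then $\arg X=\frac\pi2$ on $y=q$. The Poisson formula in the strip $\frac12<y<q$, which is a half-plane when $\g=0$, gives (iii).

(iv) For $\g>0$ the same formula gives $(\log X)'(x+i)=O(e^{-cd})$, so $|X(x+i)|\asymp|X(b+i)|$. By interlacing, $\log|X(b+i)|-\g b-O(1)$ is an alternating sum of values of $t\mapsto\log|1-e^{2\g(t-b-i)}|$. This function has bounded variation on $t\le b$, so the sum is bounded.

For $\g=0$ let $X_0=((z-\frac i2)^2-b^2)^{1/2}$. For $x>b$, interlacing gives $0<\arg X(x+\frac i2)\le\arg(x-b+\frac i2)$. So $\arg(X/X_0)$ is bounded in $L^2$ on the line $y=\frac12$. Its conjugate function $\log|X/X_0|$ is then bounded on $y=1$. In both cases (iv) follows from (i).
\end{proof}

By interlacing, the logarithm of the product of $J$'s in \eqref{ff} is bounded by the supremum plus the total variation of $\log J$ on $I$. By Lemma \ref{est}, this is $O(\log(m+2))$.

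\subsection{Replacing sums by integrals}

Let $I_k=[\l_k,\l_{k+1}]$, so that $|I_k|\le Ce^{-\pi d}$. By \eqref{xi} and Lemma \ref{est}(iii), both $2\pi/\xi'_\l(\l_k)$ and $2\pi/\xi'_\mu(\mu_k)$ equal $|I_k|+O(|I_k|^2)$.

For $k_0=K$ or $\p$, choose vectors $e_x\in L^2(\mathbb R)$, smooth in $x$, with $\av{e_x,e_y}=k_0(x-y)$. Let ${\sf e}_x=|e_x\rangle\langle e_x|$. With $k_0=K$,
\[
\mathcal D_\l=\det\Big(1+\sum_j\frac{2\pi}{\xi_\l'(\l_j)}\,{\sf e}_{\l_j}\Big).
\]
The sum differs from $\int_I{\sf e}_xdx$ by $O(1+\sum|I_k|^2)=O(1)$ in trace norm, and both operators are positive. The same applies to $\mathcal D_\mu$. Hence
\begin{equation}\label{DK}
\mathcal D_\l\asymp\mathcal D_\mu\asymp\det(1+K_I),
\end{equation}
where $K_I$ is the convolution operator restricted to $I$.

Now take $k_0=\p$, and put $A_1=1-\sum n_k{\sf e}_{\mu_k}$ and $A_0=1-\int_I{\sf e}_xdx$. Then $\mathcal D_*=\det A_1$. Divide $I$ into blocks of a fixed large length. By \eqref{Xi}, $n_k=2\pi/(|\Xi|\xi_\mu')(\mu_k)$. By the definition of $h$, the $n_k$ in a block have bounded sum. Lemma \ref{est} then gives, for a block at distance $d$ from the ends of $I$,
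\begin{equation}\label{blk}
\sum n_k\asymp1,\qquad\sum w_k\asymp h,\qquad\sum\big(\big|n_k-|I_k|\big|+|I_k|^2\big)\le Ce^{-d}.
\end{equation}

Let $\Pi$ be the operator with kernel $\p$ on $L^2(n)$, where $n=\sum n_k\d_{\mu_k}$ or $n=1_Idx$. We claim that for each block
\begin{equation}\label{Hardy}
\int_{\rm block}\varphi^2\,dn\le C(1+d)\av{\varphi,(1-\Pi)\varphi}.
\end{equation}
In the discrete case put $\varphi=h\chi$. Then $\av{\varphi,(1-\Pi)\varphi}=\frac\pi{s_0}\mathcal E(\chi)$, where
\[
\mathcal E(\chi)=\sum_kw_k\cosh(\g\mu_k)\chi_k^2+\frac12\sum_{k,l}w_kw_l\,p(\mu_k-\mu_l)(\chi_k-\chi_l)^2 .
\]
Let $\chi_U$ be the $w$-weighted root mean square of $\chi$ on a set $U$. The part of the double sum over $U\times U'$ is at least
\[
w(U)\,w(U')\,\Big(\min_{U\times U'}p\Big)(\chi_U-\chi_{U'})^2 .
\]

For $\g>0$, chain adjacent blocks up to the end of $I$, where $\cosh\g\mu\asymp h$. This gives $\chi_U^2\le C(1+d)\mathcal E/h^2$, which is \eqref{Hardy}.

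For $\g=0$, use the intervals $U_j$ on which $1+d\asymp2^j$. Here $w(U_j)\asymp2^{3j/2}\sqrt b$, so $(\chi_{U_j}-\chi_{U_{j+1}})^2\le C\mathcal E/(2^jb)$. For the central interval $U$, the first sum in $\mathcal E$ gives $\chi_U^2\le C\mathcal E/b^2$. Summation yields $\chi_{U_j}^2\le C\mathcal E/(2^jb)$, and \eqref{Hardy} follows.

For Lebesgue measure, extend $\varphi$ by zero and chain adjacent blocks to the exterior of $I$.

For $e=e_x$ or $\partial_xe_x$ and $i=0,1$ we have
\[
\av{e,A_i^{-1}e}=\|e\|^2+\sup_\varphi\frac{\big(\int\av{e,e_y}\varphi(y)\,dn(y)\big)^2}{\av{\varphi,(1-\Pi)\varphi}} .
\]
Since $|\p|+|\p'|\le C/(1+x^2)$, \eqref{Hardy} bounds this by $C(1+d)$. Concavity of $\log\det$ and \eqref{blk} now give
\begin{equation}\label{Dp}
\Big|\log\frac{\mathcal D_*}{\det(1-\p_I)}\Big|\le\max_{i=0,1}\big|{\rm tr}\,A_i^{-1}(A_1-A_0)\big|\le C .
\end{equation}

\subsection{Wiener--Hopf determinants}

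Put $t=2b$. We use the Kac--Akhiezer theorem \cite{Kac}. Suppose $k_0$ is real and even, $k_0,\hat k_0\in L^1$, $\int|x|k_0^2<\infty$ and $1+\hat k_0>0$. Then
\[
\log\det(1+k_{0,I})=\frac t{2\pi}\int\log(1+\hat k_0)+\int_0^\infty x\,\ell(x)^2dx+o(1),\qquad\hat\ell=-\log(1+\hat k_0).
\]
This applies to $K$, and to $-z\p$ with $0<z<1$. In the latter case $\ell=\ell_z=\sum z^n\p^{*n}/n$. We need the singular case $z=1$.

Let $q_n(x)$ be the density at $S_n=0$, for the random walk $S$ with step density $\p$, of the paths whose range exceeds $x$. Expanding in traces, as in \cite{Kac}, gives for $z\le1$
\[
\log\det(1-z\p_I)=\frac t{2\pi}\int\log(1-z\hat\p)+\sum_n\frac{z^n}n\int_0^tq_n(x)\,dx .
\]
Letting $t\to\infty$ at fixed $z<1$ shows that $\sum\frac{z^n}n\int_0^\infty q_n=\int_0^\infty x\ell_z^2$.

Put $\iota=2$ for $\g>0$ and $\iota=1$ for $\g=0$, and let $a_n=n^{1/\iota}$. Then
\[
q_n(x)\le Ca_n^{-1}\min(1,a_n^2/x^2).
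\]
For $\g>0$, apply Kolmogorov's inequality to one half of the path and bound the density of the other half. For $\g=0$ the walk is Cauchy. Stop it when it leaves $[-x/2,x/2]$; the return density is then at most $Cn/x^2$. Splitting the sum at $n=t^\iota$, we obtain
\[
\sum_n\frac1n\int_0^tq_n=\int_0^\infty x\,\ell_z^2\,dx+O(1),\qquad z=1-t^{-\iota}.
\]

The functions $\ell_z$ are uniformly bounded. For $\g>0$, the only zeros of $1-z\hat\p$ near the real axis are $\pm i\epsilon$, with $\epsilon\asymp1/t$. Hence $x\ell_z(x)=e^{-\epsilon x}+O(e^{-cx})$, and the integral is $\log t+O(1)$.

For $\g=0$ we have $\ell_z=\sum z^n/\pi(n^2+x^2)$. This equals $\frac1{2x}+O(x^{-2}+(xt)^{-1/2})$ on $[1,t]$, and it is $O(t/x^2)$ for $x>t$. The integral is $\frac14\log t+O(1)$.

Finally,
\[
\frac{1-\hat\p}{1+\hat K}=\tanh\frac\o2\,\tanh q\o,
\]
and the logarithm of this function has integral $-\frac\pi2(\pi+\g)$. With \eqref{DK} and \eqref{Dp}, this gives
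\begin{equation}\label{ratio}
\frac{\mathcal D_*^2}{\mathcal D_\l\mathcal D_\mu}\asymp e^{-(\pi+\g)b}\times\begin{cases}b^2,&\g>0,\\ b^{1/2},&\g=0.\end{cases}
\end{equation}

\subsection{The factor $\Gamma$}

For $\g=0$ we have $\Gamma=1$. Let $\g>0$, and put $\Theta=e^{\g b}$, $\kappa_k=w_k\cosh\g\mu_k$ and $y_k=\tanh\g\mu_k$. The solution $\psi$ of \eqref{psi} is odd. The maximum principle on odd functions gives $0\le\psi_k\le1$ for $\mu_k>0$. Moreover $\psi$ minimizes
\[
\mathcal F=\sum_k\kappa_k(\psi_k-y_k)^2+\frac12\sum_{k,l}w_kw_l\,p(\mu_k-\mu_l)(\psi_k-\psi_l)^2 .
\]
The trial function $\mu/b$ gives $\min\mathcal F\le C\Theta^2/b$. Chaining block averages from one end of $I$ to the other gives the reverse inequality.

On the other hand,
\[
\min\mathcal F=\sum_k\kappa_ky_k(y_k-\psi_k)=2\mathcal J+O(\Theta),\qquad
\mathcal J=\sum_{\mu_k>0}\kappa_k(y_k-\psi_k).
\]
By \eqref{psi}, \eqref{blk} and $p(x)\asymp e^{-\g|x|}$,
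\[
\mathcal J=\sum_{\mu_k>0\ge\mu_l}w_kw_l\,p(\mu_k-\mu_l)(\psi_k-\psi_l)\asymp\Theta\sum_{\mu_k>0}w_k\psi_ke^{-\g\mu_k}.
\]
So the last sum is of order $\Theta/b$.

By its definition,
\[
\Gamma\asymp1+\sum_{\mu_k>0}w_k\psi_k\min(\mu_k,1)e^{-\g\mu_k}.
\]
For $0<\mu_k\le1$, equation \eqref{psi} and the oddness of $\psi$ give $h(\mu_k)\psi_k\le C\Gamma$. Hence $\sum_{0<\mu_k\le1}w_k\psi_k\le C\Gamma$, and the factor $\min(\mu_k,1)$ may be dropped. Thus $\Gamma\asymp e^{\g b}/b$.

Insert this and \eqref{ratio} in \eqref{ff}. Up to factors $C(m+2)^{\pm C}$, the result is $f_m^2=e^{-\pi\nu b}$ for $\g>0$ and $f_m^2=b^{1/2}e^{-\pi b}$ for $\g=0$. Since $e^{\pi b}\asymp L/(m+1)$, Proposition \ref{P1} follows.

\begin{thebibliography}{99}\small
\bibitem{Zhang} X. Zhang, Y.-Y. Li, J. Cao, W.-L. Yang, K. Shi and Y. Wang, Nucl. Phys. B 893 (2015) 70.
\bibitem{LP} A. Luther and I. Peschel, Phys. Rev. B 12 (1975) 3908; F. D. M. Haldane, Phys. Rev. Lett. 45 (1980) 1358.
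\bibitem{Aff} I. Affleck, J. Phys. A 31 (1998) 2761.
\bibitem{Ryan} K. Ryan, arXiv:2608.21306.
\bibitem{log} I. Affleck, D. Gepner, H. J. Schulz and T. Ziman, J. Phys. A 22 (1989) 511; T. Giamarchi and H. J. Schulz, Phys. Rev. B 39 (1989) 4620; R. R. P. Singh, M. E. Fisher and R. Shankar, Phys. Rev. B 39 (1989) 2562.
\bibitem{LZ} S. Lukyanov and A. Zamolodchikov, Nucl. Phys. B 493 (1997) 571.
\bibitem{McCoy} B. M. McCoy, Phys. Rev. 173 (1968) 531.
\bibitem{BM} G. Benfatto and V. Mastropietro, Rev. Math. Phys. 13 (2001) 1323.
\bibitem{KKMST} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and V. Terras, arXiv:0903.2916 and arXiv:1003.4557; K. K. Kozlowski, arXiv:1903.00207.
\bibitem{Kul} G. V. Kulkarni, arXiv:2012.02367.
\bibitem{Potts} H.-B. Chen, H. Duminil-Copin, T. He, F. Jacopin, D. Krachun, I. Manolescu and J. Xia, arXiv:2605.30030; E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, arXiv:2610.08507.
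\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, arXiv:2603.06268.
\bibitem{OAI} OpenAI, {\it The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$}, preprint (2026), github.com/openai/math.
\bibitem{KBI} V. E. Korepin, N. M. Bogoliubov and A. G. Izergin, {\it Quantum Inverse Scattering Method and Correlation Functions}, Cambridge University Press, 1993.
\bibitem{KZ} A. Kl\"umper and J. Zittartz, Z. Phys. B 71 (1988) 495.
\bibitem{KR} A. N. Kirillov and N. Yu. Reshetikhin, J. Phys. A 20 (1987) 1565.
\bibitem{Asano} T. Asano, J. Phys. Soc. Jpn. 29 (1970) 350; M. Suzuki and M. E. Fisher, J. Math. Phys. 12 (1971) 235; B. Wong, S. Bravyi, D. Gosset and Y. Liu, arXiv:2602.03605.
\bibitem{Anari} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant and T.-D. Vuong, arXiv:2004.07220.
\bibitem{LS} E. H. Lieb and A. D. Sokal, Commun. Math. Phys. 80 (1981) 153.
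\bibitem{DLS} F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. 18 (1978) 335; T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. 53 (1988) 1019.
\bibitem{LR} E. H. Lieb and D. W. Robinson, Commun. Math. Phys. 28 (1972) 251; M. B. Hastings and T. Koma, Commun. Math. Phys. 265 (2006) 781.
\bibitem{PS} L. Pitaevskii and S. Stringari, J. Low Temp. Phys. 85 (1991) 377.
\bibitem{SW} R. F. Streater and A. S. Wightman, {\it PCT, Spin and Statistics, and All That}, Benjamin, 1964, Section 4.2.
\bibitem{DFZ} G. F. Dell'Antonio, Y. Frishman and D. Zwanziger, Phys. Rev. D 6 (1972) 988.
\bibitem{W} A. S. Wightman, Ann. Inst. H. Poincar\'e A 1 (1964) 403.
\bibitem{YY} C. N. Yang and C. P. Yang, Phys. Rev. 150 (1966) 321; K. K. Kozlowski, arXiv:1508.05741; H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia, Commun. Math. Phys. 395 (2022) 1383.
\bibitem{KMT} N. A. Slavnov, Theor. Math. Phys. 79 (1989) 502; N. Kitanine, J. M. Maillet and V. Terras, Nucl. Phys. B 554 (1999) 647.
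\bibitem{Kac} M. Kac, Duke Math. J. 21 (1954) 501; A. B\"ottcher and B. Silbermann, {\it Analysis of Toeplitz Operators}, 2nd ed., Springer, 2006, Chapter 10.
\end{thebibliography}

\end{document}
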